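\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\s{\sigma}
\def\o{\omega}
\def\G{\Gamma}
\newcommand{\qed}{\hfill\ensuremath{\Box}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{{\cal I}}
\newcommand{\X}{{\cal X}}
\newcommand{\V}{{\cal V}}
\newcommand{\Var}{{\rm Var}}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}
{\sc\Large ultrametricity in the site-diluted\\[2mm] edwards-anderson model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1truecm
\begin{abstract}\noindent
If the vacant sites percolate, the link overlap of the site-diluted nearest-neighbor spin glass is ultrametric at every positive temperature, and its tree is a Ruelle cascade. The Hamiltonian is not perturbed, and the couplings need be neither Gaussian nor symmetric.
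\end{abstract}

\section{Introduction}
The Parisi theory \cite{MPV} predicts that the equilibrium states of a spin glass form a tree: among the three overlaps of three replicas, the two smallest are equal. Whether this survives in the finite-dimensional Edwards-Anderson model \cite{EA} has long been debated, mostly on numerical grounds \cite{CGGPV,JK}.

The rigorous approach began with the overlap identities of Guerra \cite{G}, Aizenman-Contucci \cite{AC} and Ghirlanda-Guerra \cite{GG}. Contucci and Giardin\`a \cite{CG} proved them, on average over the temperature, for the normalized covariance of any Gaussian Hamiltonian with extensive variance. They also pointed out that these identities do not contain ultrametricity. Panchenko \cite{P1} showed that ultrametricity follows once the identities hold for all powers of the overlap. The higher powers are usually produced by adding a perturbation, which is how Contucci, Mingione and Starr \cite{CMS} treated finite-dimensional models. A perturbation that leaves the free energy unchanged may still change the Gibbs state. For even mean-field models it was recently removed by Aronow and Lopatto \cite{AL}. For unperturbed short-range models, the closest results are the stochastic stability of the link overlap, due to Arguin and Damron \cite{AD}, and the single-replica equivalence of Newman, Read and Stein \cite{NRS}.

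Here we prove ultrametricity for an unperturbed nearest-neighbor model: the Edwards-Anderson model on $\Z^d$, $d\ge3$, with randomly removed sites, whenever the vacancies percolate. The result holds at every positive temperature, in every covariant metastate, and for every coupling distribution of full support. In a random field it covers the spin overlap too. The undiluted model is not covered.

The proof has two steps. First, the disorder already contains the missing perturbation. With positive probability a chain of vacancies is occupied by spins that are strongly tied to each other and almost decoupled from everything else. Such wires can couple distant bonds through their product, which gives the identities for all powers of the overlap on the bonds that wires can reach. (Simulating many-body terms by pair couplings is a known device \cite{Ch,DC}.) Second, we pass from these bonds to all bonds. Any ball can be emptied by switching off reachable couplings one at a time. An observable that does not react to reachable couplings therefore reacts to none.

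Section 2 contains the definitions, Section 3 the results and Section 4 the proofs.

\section{Definitions}
We consider spins $\s_x=\pm1$, $x\in\Z^d$, and write $\s_X=\prod_{x\in X}\s_x$.

\begin{enumerate}
\item {\it Disorder}.\\
The set $\X$ of {\it terms} consists either of the nearest-neighbor bonds (zero field) or of the bonds and the single sites (random field). Let $\X_0$ contain one term from each translation class. The disorder $\o=(\eta,J)$ is a family of independent variables. Each site is {\it occupied} ($\eta_x=1$) with probability $p$, and {\it vacant} ($\eta_x=0$) otherwise. The law of $J_X$ depends only on the class of $X$ and has support $\R$. We write $\eta_X=\prod_{x\in X}\eta_x$, and $p_c$ for the site percolation threshold of $\Z^d$.

\item {\it Hamiltonian}.
\be
-\beta H(\s)=\sum_{X\in\X}K_X\s_X\,,\qquad K_X=K_X(\o)=\beta\,\eta_XJ_X\,.
\ee
It is convenient to keep a spin on each vacant site. In any Gibbs state these spins are fair coins, independent of each other and of the rest.

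\item {\it Local change of a Gibbs state}.\\
If $\G$ is a Gibbs state for $K$ and $y\in\R^{\X}$ has finite support, then
\be
\G^y(F)=\G(Fe^{y\cdot\s})/\G(e^{y\cdot\s})\,,\qquad y\cdot\s=\sum_Xy_X\s_X\,,
\ee
is a Gibbs state for $K+y$, with the same null sets as $\G$.

\item\label{meta} {\it Metastate} \cite{AW,NS}.\\
A metastate is a translation invariant law of a pair $(\o,\G)$, with $\o$ as above and $\G$ a Gibbs state for $K(\o)$, that is covariant in the following sense. For finite $D\subset\Z^d$, let $\o_D$ collect the $\eta_x$ with $x\in D$ and the $J_X$ with $X\cap D\ne\emptyset$. Let $\xi$ be an independent copy of $\o_D$, and let $\o^\xi$ be $\o$ with $\o_D$ replaced by $\xi$. Then the map
\be\label{swap}
(\o,\xi,\G)\mapsto(\o^\xi,\o_D,\G^y)\,,\qquad y=K(\o^\xi)-K(\o)\,,
\ee
preserves the law. These properties hold on a finite torus and pass to weak limits. So every limit point of the periodic systems is a metastate.

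\item {\it Quenched state}.\\
Given $(\o,\G)$, the replicas $\s^1,\s^2,\dots$ are independent samples from $\G$. We write $\E$ for the average over everything.

\item {\it Macroscopic observables}.\\
Let $\I_n$ be the $\s$-field generated by the upper limits, over growing cubes, of the spatial averages of bounded local functions of $(\o,\s^1,\dots,\s^n)$. By the ergodic theorem, $\I_n$ coincides up to null sets with the translation invariant $\s$-field of these variables. An $\I_n$-measurable function is unchanged by translations and by finite modifications of the disorder or of the spins. We always use such versions.

\item {\it Accessible terms}.\\
A {\it ray} is an infinite self-avoiding path of vacant sites. A term $X$ is {\it accessible} if $\eta_X=1$ and each site of $X$ is adjacent to the starting point of a ray, these $|X|$ rays being disjoint. We write $\chi_X$ for the indicator of this event.

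\item {\it Overlaps}.\\
For $Y\in\X_0$, with $\Lambda$ running over growing cubes,
\be
q^Y_{12}=q^Y(\s^1,\s^2)=\lim_\Lambda\frac1{|\Lambda|}\sum_{z\in\Lambda}\eta_{Y+z}\,\s^1_{Y+z}\s^2_{Y+z}\,,\qquad
q=\frac1{|\X_0|}\sum_{Y\in\X_0}q^Y .
\ee
The {\it accessible overlap} $r$ is defined like $q$, with $\chi$ in place of $\eta$. The limits exist almost surely. In zero field $q$ is the link overlap, which for identically distributed centered Gaussian couplings is proportional to the normalized covariance of \cite{CG}. In a field, $q^{\{0\}}$ is the spin overlap.
\end{enumerate}

\section{Results}
\begin{theorem}\label{main}
Let $d\ge3$, $0<p<1-p_c$ and $0<\beta<\infty$. In every metastate the following statements hold almost surely.
\begin{itemize}
\item[(i)] The overlap $q$ is ultrametric,
\be\label{um}
q_{12}\ge\min(q_{13},q_{23})\,,
\ee
and so is $q^Y$ for each $Y\in\X_0$.
\item[(ii)] All overlaps follow one tree: $q_{12}<q_{13}$ if and only if $r_{12}<r_{13}$, and $r_{12}\le r_{13}$ implies $q^Y_{12}\le q^Y_{13}$.
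\item[(iii)] There is a random probability measure $\zeta$ on $[-1,1]$, determined by $(\o,\G)$ and $\I_1$-measurable, such that for all $n\ge1$ and bounded Borel $\phi$
\be\label{gg}
\E\left[\phi(r_{1,n+1})\mid\I_n\right]=\frac1n\int\phi\,d\zeta+\frac1n\sum_{l=2}^n\phi(r_{1l})\,.
\ee
Hence, given $\zeta$, the array $(r_{ll'})_{l\ne l'}$ is the overlap array of the Ruelle probability cascade with parameter $\zeta$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The hypothesis leaves room for an infinite cluster of spins in every dimension $d\ge3$, since $p_c<1/2$ there \cite{CR}. For $d=3$ the range $p_c<p<1-p_c$ is numerically $0.312<p<0.688$. As $p_c\to0$ for $d\to\infty$, any fixed dilution is covered in high enough dimension.
\end{remark}

\begin{remark}\rm
The theorem gives a dichotomy. If $\zeta$ is a point mass, the link overlap of two samples from $\G$ is constant. Otherwise $\G$ splits into infinitely many nested clusters, and whenever $\alpha=\zeta([-1,c])\in(0,1)$ the classes of the relation $r>c$ have Poisson-Dirichlet weights with parameter $\alpha$. We do not decide which case occurs. (For undiluted Gaussian models, triviality at almost all parameters has been announced in \cite{IS}. We make no use of that work.)
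\end{remark}

\begin{remark}\rm
No Gaussian integration by parts, gauge symmetry or moment condition enters the proof, and no temperature is excluded. This is why $\zeta$ is allowed to be random: the couplings may have a ferromagnetic bias, and coexisting phases are not ruled out.
\end{remark}

\begin{remark}\rm
In finite volume the theorem reads as follows. Along any sequence of tori on which the metastate converges, measure the overlaps in a window and let the window grow after the torus. Then the probability that (\ref{um}) fails by more than $\varepsilon$ tends to zero, for each $\varepsilon>0$. We do not treat the overlap averaged over the whole torus. Also, (ii) says that $q$ and $r$ order the replicas in the same way; we do not claim that $q$ is a deterministic function of $r$.
\end{remark}

\section{Proof}
Part (iii) is proved in subsections \ref{s1} and \ref{s2}. Subsection \ref{s3} relates accessible terms to all terms, and subsection \ref{s4} deduces (ii) and (i).

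We use the following published results. Since $1-p>p_c$, the vacant sites have a unique infinite cluster \cite{BK}, and they percolate in the slab $\Z^2\times\{0,\dots,h-1\}^{d-2}$ for some $h$ \cite{GM}. A weakly exchangeable positive semidefinite array that satisfies (\ref{gg}) with a deterministic $\zeta$ is ultrametric \cite{P1}, and its law is that of the Ruelle cascade with parameter $\zeta$ \cite[Chapter 2]{P2}. The Chinese restaurant process with parameters $0<\alpha<1$, $\theta>-\alpha$ has positive block frequencies summing to one, and the $j$-th largest is asymptotic to $Cj^{-1/\alpha}$ with a random $C\in(0,\infty)$ \cite[Chapter 3]{Pi}.

\subsection{Stochastic stability}\label{s1}
The first lemma is a form of the stability used in \cite{AD,NRS}.

\begin{lemma}\label{stab}
Let $\Psi$ be bounded and $\I_n$-measurable, and let $V$ depend on finitely many spins of $\s^1$. Assume either $\E[\Psi\mid\I_1]=0$, or $\E\Psi=0$ and $V=1$. Then almost surely, for all finitely supported $y$,
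\be
M(\o,y):=\E\left[(\G^y)^{\otimes n}(\Psi V)\mid\o\right]=0\,.
\ee
\end{lemma}
{\bf Proof.} Let $F$ be a bounded function of $(\o,\s^1)$. Since $\Psi$ is translation invariant, we may replace $F$ by its spatial averages in $\E[\Psi F]$, which gives $\E[\Psi F]=\E[\Psi\,\E(F\mid\I_1)]$. If $F$ depends on $\o$ only, then $\E(F\mid\I_1)$ is constant. In both cases we obtain $M(\o,0)=0$.

The function $\Psi$ is unchanged when $\o$ is replaced by $\o^\xi$. By (\ref{swap}), for every bounded $g$,
\[
\E\left[g(\o,\xi)\,M\big(\o,K(\o^\xi)-K(\o)\big)\right]=\E\left[g(\o^\xi,\o_D)\,M(\o,0)\right]=0\,.
\]
So $M(\o,K(\o^\xi)-K(\o))=0$ for almost all $(\o,\xi)$. Take $\xi$ with all sites of $D$ occupied. The couplings have full support, so the vectors $K(\o^\xi)-K(\o)$ approximate every $y$ supported on terms contained in $D$. Finally, $M$ is continuous in $y$. \qed

\subsection{Wires, the identities for $r$}\label{s2}
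\begin{lemma}\label{wire}
Fix $k\ge1$. There are almost surely finite radii $\rho(X)$, covariant functions of $\eta$, and $t_0>0$ with the following property. Let $X_1,\dots,X_k$ be accessible terms whose $\rho(X_i)$-neighborhoods are disjoint, and let $\psi=\prod_i\s_{X_i}$. For $|t|<t_0$ there are a finite set $W$ of vacant sites and finitely supported vectors $y_j$ such that the average of $e^{y_j\cdot\s}$ over the spins in $W$, multiplied by a constant, converges uniformly to $e^{t\psi}$.
\end{lemma}
{\bf Proof.} Let $\V$ be the graph of vacant sites. Two facts hold almost surely. For every finite $T$, the graph $\V\setminus T$ has exactly one infinite component, because making $T$ occupied is an absolutely continuous operation. Also $\V$ contains infinitely many disjoint rays, because disjoint slabs percolate independently.

{\it Small cuts are local.} For every vacant $v$ and every $b$ there is a least finite $\rho_b(v)$ such that, whenever $|T|\le b$, the component of $v$ in $\V\setminus T$ is either infinite or within distance $\rho_b(v)$ of $v$. Suppose not. Then there are sets $T_j$, $|T_j|\le b$, for which this component is finite but has diverging diameter. Along a subsequence $T_j=T\cup T_j'$, with $T$ fixed and $T'_j$ escaping to infinity. The component of $v$ in $\V\setminus T$ is infinite, so it contains $b+1$ disjoint rays, joined to $v$ by finite paths. For large $j$ the set $T_j'$ misses these paths and one of the rays. This is a contradiction.

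{\it Rooms.} Put $m=2k$ and $L=2^{m-1}$. Setting all coordinates after the third to zero, define a box and its {\it ports} by
\[
Q=\{1,\dots,L\}\times\{0,1\}\times\{1,\dots,mh\}\,,\qquad v_i=(0,0,ih)\,,\quad 1\le i\le m\,.
\]
The ports lie in disjoint translates of the slab, and these remain connected after $Q$ is removed. So with positive probability $Q$ is vacant and the ports start $m$ disjoint rays outside $Q$. By ergodicity, infinitely many translates of $Q$ have this property. We call them rooms.

{\it Wires.} Put $b=m+|Q|$ and $\rho(X)=2+\max\rho_b(v)$, the maximum being over the vacant neighbors of $X$ (and zero if there are none). Given the $X_i$, choose a room, again called $Q$, outside their neighborhoods. Let $S=\bigcup_iX_i$, so that $|S|\le m$. We claim that in the graph on $S\cup(\V\setminus Q)$ no set $T$ with $|T|<|S|$ separates $S$ from the ports. For some $i$, fewer than $|X_i|$ points of $T$ lie in the neighborhood of $X_i$. Hence some site of $X_i$ is not in $T$ and its ray leaves that neighborhood without meeting $T$. By the choice of $\rho$, this ray starts in the infinite component of $\V\setminus(T\cup Q)$. One of the port rays avoids $T$ and lies in the same component, which proves the claim. By Menger's theorem, disjoint vacant paths outside $Q$ join the sites of $S$ to distinct ports.

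{\it The circuit.} Consider the $m$ input lines $\{(a,0,ih):0\le a\le L\}$ and the $L$ hidden lines $\{(a,1,z):1\le z\le mh\}$. Each input line is joined to each hidden line by exactly one bond. Put a coupling $j$ on all bonds along the paths and the lines. If $|S|<m$, which happens only in a field, put a field $j$ on the unused ports. As $j\to\infty$, input line $i$ takes a value $s_i$, equal to the spin of its site of $S$ or to $1$, and $\prod_is_i=\psi$.

Fix a sign $\pm$ and label the hidden lines by the vectors $\epsilon\in\{-1,1\}^m$ with $\prod_i\epsilon_i=\pm1$. Put the coupling $\gamma\epsilon_i$ between hidden line $\epsilon$ and input line $i$. This defines $y_j$. After summing over the vacant spins and normalizing, the logarithm of the weight tends to
\be\label{circ}
\sum_\epsilon\log\cosh\Big(\gamma\sum_i\epsilon_is_i\Big)={\rm const}\pm L\,c(\gamma)\,\psi\,.
\ee
Here $c(\gamma)$ is the coefficient of $\prod_is_i$ in the multilinear expansion of $\log\cosh(\gamma\sum_is_i)$. All other nonconstant monomials cancel in the sum over $\epsilon$. We have $c(\gamma)=(\log\cosh)^{(m)}(0)\,\gamma^m+O(\gamma^{m+2})$, and this derivative is nonzero for even $m$. So $\pm Lc(\gamma)$ takes all values near zero. \qed

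\begin{lemma}\label{ggl}
Part (iii) of Theorem \ref{main} holds.
\end{lemma}
{\bf Proof.} Fix $k$ and terms $X_1,\dots,X_k$, and write $\psi^l=\psi(\s^l)$. Let $\G_t$ be the state proportional to $e^{t\psi}\G$. Work on the event, determined by $\o$, that the terms satisfy the hypothesis of Lemma \ref{wire}. The spins in $W$ are independent fair coins under $\G$, and macroscopic observables do not depend on them. Lemmas \ref{stab} and \ref{wire} therefore give, for $|t|<t_0$,
\be\label{adm}
\E\left[\G_t^{\otimes n}(\Psi V)\mid\o\right]=0
\ee
in two cases: $\E[\Psi\mid\I_1]=0$ with $V=\psi^1$, and $\E\Psi=0$ with $V=1$.

In the first case we differentiate at $t=0$. Using $(\psi^1)^2=1$ and $\E[\Psi\mid\o]=0$, we find
\[
\E\Big[\Psi\Big(\sum_{l=2}^n\psi^1\psi^l-n\,\psi^1\psi^{n+1}\Big)\,\Big|\,\o\Big]=0\,.
\]
Sum this over the admissible $k$-tuples of terms in a cube $\Lambda$, divide by $(|\X_0||\Lambda|)^k$ and take expectations. The radii $\rho(X)$ are stationary and finite, so the expected fraction of tuples with intersecting neighborhoods tends to zero. In the limit $\psi^1\psi^l$ is replaced by $r_{1l}^k$. Now let $\Psi$ be any bounded $\I_n$-measurable function and apply the result to $\Psi-\E[\Psi\mid\I_1]$. Together with exchangeability this gives
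\be\label{mom}
n\,\E[r_{1,n+1}^k\mid\I_n]=z_1+\sum_{l=2}^nr_{1l}^k\,,\qquad z_1=\E[r_{12}^k\mid\I_1]\,.
\ee
As $k$ is arbitrary, (\ref{gg}) holds with $\zeta$ the conditional law of $r_{12}$ given $\I_1$.

It remains to show that $\zeta$ is the same for all replicas, an instance of single-replica equivalence \cite{NRS}. Let $z_2$ be the function $z_1$ evaluated at $\s^2$. Use the second case of (\ref{adm}) with $n=1$ and $\Psi=z_1-\E z_1$. The second derivative of $\G_t(\Psi)$ at zero is $-2\G(\Psi\psi)\G(\psi)+2\G(\Psi)\G(\psi)^2$. Averaging over tuples as before gives $\E[z_1r_{12}^k]=\E[z_1r_{23}^k]$. The left side is $\E z_1^2$. By (\ref{mom}), the right side is $\frac12\E[z_1(z_2+r_{12}^k)]=\frac12\E z_1z_2+\frac12\E z_1^2$. Thus $\E(z_1-z_2)^2=0$ for every $k$, and $\zeta$ is a function of $(\o,\G)$. Given $\zeta$, the array $r$ is exchangeable and positive semidefinite, so the results quoted from \cite{P1,P2} apply. \qed

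\medskip
The measure $\zeta$ is invariant under translations and under the map (\ref{swap}), and by ergodicity it is independent of $\o$. Conditioning on $\zeta$ therefore gives again a metastate in which (\ref{gg}) holds. {\it From now on we assume that $\zeta$ is deterministic.} In particular $r$ is ultrametric. We write $r^{(n)}$ for the array of the first $n$ replicas and $r^{(\infty)}$ for the whole array. The next lemma collects standard consequences of (\ref{gg}).

\begin{lemma}\label{casc}
\begin{itemize}
\item[(a)] Given $r^{(n)}$, the array $r^{(\infty)}$ is independent of $\I_n$.
\item[(b)] Let $c$ be an atom of $\zeta$ with $\alpha=\zeta([-1,c])<1$. Up to a null set, $\{\s':r(\s^1,\s')=c\}$ is a union of infinitely many classes of the relation $r>c$. Their weights $w_j>0$ satisfy $\sum_jw_j^s<\infty$ if and only if $s>\alpha$.
\item[(c)] Using $r^{(\infty)}$ and independent randomness, one can choose distinct indices $l_1,l_2,\ldots\ge2$ such that the $c_i=r_{1l_i}$ are independent with law $\zeta$, and $r_{l_il_j}=\min(c_i,c_j)$ for $i\ne j$.
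\end{itemize}
\end{lemma}
{\bf Proof.} (a) Given $r^{(n)}$, any two events of the form $\{r_{l,n+1}>c\}$, $l\le n$, are nested or disjoint, by ultrametricity. By (\ref{gg}) their conditional probabilities given $\I_n$ depend only on $r^{(n)}$. They determine the conditional law of $r^{(n+1)}$. Now iterate.

(b) Put $\alpha'=\zeta([-1,c))<\alpha$. Suppose that $m$ of the first $n$ replicas lie in the class of $\s^1$ for the relation $r\ge c$, and that they form classes of sizes $n_j$ for $r>c$. By (\ref{gg}), the next replica joins the large class with probability $(m-\alpha')/n$ and the $j$-th small class with probability $(n_j-\alpha)/n$. So the large class is partitioned by the Chinese restaurant process with parameters $(\alpha,-\alpha')$. Remove the small class of $\s^1$.

(c) By (\ref{gg}), $(r_{1l})_{l\ge2}$ is a Blackwell-MacQueen urn \cite{BM}: at step $n$ it makes a fresh draw from $\zeta$ with probability $1/n$, and otherwise repeats an earlier value. Every atom of $\zeta$ occurs infinitely often. If $\zeta$ has a nonatomic part, the distinct nonatomic values form an infinite independent sample from it. For each $i$, choose independently either ``nonatomic'' or a particular atom, with the probabilities given by $\zeta$. In the first case take a replica with the next unused nonatomic value. For an atom as in (b), take a replica from an unused class. For an atom with $\zeta([-1,c])=1$, take any unused replica with that value. \qed

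\subsection{Excavation, from accessible terms to all terms}\label{s3}
Let $B_N$ and $S_N$ be the $\ell^1$ ball and sphere of radius $N$ about the origin. For $x\in S_N$, let $U(x)$ be the set of its neighbors in $S_{N+1}$. Mark the vacant sites of $S_{N+1}$ and apply repeatedly the following rule: if all sites but one of some $U(x)$ are marked, mark the last one. We say that $S_{N+1}$ is {\it spanned} if all its sites become marked. This is the zero forcing rule of \cite{AIM}. We analyze it by the induction on dimension that is customary in bootstrap percolation \cite{S}.

\begin{lemma}\label{span}
The probability that $S_{N+1}$ is not spanned is summable in $N$.
\end{lemma}
{\bf Proof.} Let $\Delta_k(N)=\{z\in\Z_{\ge0}^k:\sum_iz_i=N\}$. Mark its points independently with probability $1-p$, and apply the rule to the sets $\{x+e_1,\dots,x+e_k\}$, $x\in\Delta_k(N-1)$. Let $\varepsilon_k(N)$ be the probability that $\Delta_k(N)$ is not spanned. We show that $\varepsilon_k(N)$ decays faster than any power of $N$. For $k=1$ it vanishes when $N\ge1$.

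Let $k\ge2$. Suppose that a subsimplex $b+\Delta_k(j)$ of $\Delta_k(N)$ is fully marked and that $b_i\ge1$. The subsimplex $b-e_i+\Delta_k(j+1)$ is obtained by adding a face, which is a copy of $\Delta_{k-1}(j+1)$. On this face the rule reduces to the rule in $k-1$ variables. So a marked subsimplex grows to all of $\Delta_k(N)$ if each added face is spanned by its own marks.

Start from a fully marked subsimplex of a large fixed size $j_0$ and use $\sum_{j>j_0}\varepsilon_{k-1}(j)<1$. This shows that $1-\varepsilon_k(N)\ge\delta>0$ uniformly in $N$. Next, $\Delta_k(N)$ contains at least $\sqrt N-2$ disjoint subsimplices of size $\lfloor\sqrt N\rfloor$, and there are at most $k(N+1)^k$ faces of subsimplices. Hence
\[
\varepsilon_k(N)\le(1-\delta)^{\sqrt N-2}+k(N+1)^k\sup_{j>\sqrt N}\varepsilon_{k-1}(j)\,,
\]
which completes the induction.

Now divide $S_{N+1}$ into at most $3^d$ pieces according to the signs $+,-,0$ of the coordinates. A piece with $k$ nonzero coordinates is a copy of $\Delta_k(N+1-k)$. If $x\in S_N$ has the same signs, then $U(x)$ consists of one of the above sets in that piece, together with sites having more nonzero coordinates. Treating the pieces in decreasing order of $k$, we see that $S_{N+1}$ is spanned if every piece is. \qed

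\medskip
We call a coupling vector $K'$ {\it compatible} with $\eta'$ if $K'_X=0$ whenever $\eta'_X=0$. A {\it move} replaces one coordinate $K'_X$ by zero, in one of two situations:
\begin{itemize}
\item[(M1)] $X$ is accessible for some finite modification $\eta'$ of $\eta$ with which $K'$ is compatible;
\item[(M2)] $X$ is a bond, and one of its endpoints belongs to no other term with nonzero coupling.
\end{itemize}

\begin{lemma}\label{dig}
Almost surely every finite set lies in a ball $B$ with the following property. Starting from any $K'$ compatible with $\eta$, finitely many moves set to zero all the couplings of the terms that meet $B$, and change no other coupling.
\end{lemma}
{\bf Proof.} Fix a large $N_0\ge3d$ and consider three events: $B_{N_0}$ is vacant; two disjoint rays start in $B_{N_0-2}$; and $S_{N+1}$ is spanned for every $N>N_0$. Each has positive probability, the last by Lemma \ref{span}, and each is increasing in the set of vacancies. By the Harris inequality they occur together with positive probability. By ergodicity they occur almost surely around some center, which we take as the origin.

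Call a site {\it cleared} if it is vacant or if we have already set to zero all the couplings of the terms containing it. Let $\eta'$ denote $\eta$ with the cleared sites made vacant. Assume that $B_{N-1}$ is cleared, $N>N_0$. We show how to clear $S_N$. Call a site of $S_{N+1}$ marked if it is vacant or adjacent to a cleared site of $S_N$.

Let $x\in S_N$ be uncleared, and let $x'\in U(x)$ be occupied and marked, hence adjacent to a cleared $\tilde x\in S_N$. We claim that $\{x,x'\}$ is accessible for $\eta'$. Let $e$ be the signed unit vector along a coordinate of $x'$ of largest modulus, which is at least $3$. The paths
\[
(x,\;x-e,\;x-2e)\qquad\mbox{and}\qquad(x',\;\tilde x,\;\tilde x-e,\;\tilde x-2e)
\]
are disjoint, run through cleared sites after their first vertex, and end in $B_{N-2}$. Delete any one vertex $v$. One of these paths survives, and so does one of the two rays. Moreover $B_{N-2}\setminus\{v\}$ is connected within $B_{N-1}\setminus\{v\}$, since $v$ can be bypassed along one or two unit squares. So no single vertex separates $\{x,x'\}$ from infinity, and Menger's theorem proves the claim. In a field the term $\{x\}$ is accessible as well, through $B_{N-1}$.

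Suppose now that at most one site of $U(x)$ is unmarked. Using (M1), switch off the field at $x$ and the bonds from $x$ to the occupied marked sites. There are no bonds inside $S_N$, so at most one nonzero coupling at $x$ remains, and (M2) removes it. Now $x$ is cleared and all of $U(x)$ is marked. The marks therefore spread at least as under the rule above. As $S_{N+1}$ is spanned, all its sites become marked, and then every site of $S_N$ can be cleared. By induction we can clear $B_N$ for every $N>N_0$. \qed

\medskip
Fix $Y\in\X_0$, write $\s=\s^1$, and put $\varphi(\s')=q^Y(\s,\s')$. We call a measurable function $\Phi(\o,\G,\s)$ {\it regular} if it is translation invariant, is unchanged by finite modifications of $\o$, and almost surely has the following form. There are $s\in[0,1]$, a probability vector $(a_j)$, and disjoint sets $A_j$ of positive $\G$-measure, each insensitive to finite spin changes, such that with $\G_j=\G(\,\cdot\mid A_j)$ and for all finitely supported $y$,
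\be\label{reg}
\Phi(y):=\Phi(\o,\G^y,\s)=\frac{\sum_ja_j\,\G_j(e^{y\cdot\s'})^s\;\G_j^y(\varphi)}{\sum_ja_j\,\G_j(e^{y\cdot\s'})^s}\,.
\ee
The first and second partial derivatives of $\Phi(y)$ are bounded by an absolute constant. With $\varphi_j=\G_j(\varphi)$, differentiation gives $\partial_X\Phi(0)=\int\s'_X\,d\lambda(\s')$, where
\be\label{lam}
\lambda=\sum_ja_j\lambda_j\,,\qquad d\lambda_j=\big[(\varphi-\varphi_j)+s(\varphi_j-\Phi(0))\big]\,d\G_j\,.
\ee
The signed measure $\lambda$ has total mass zero, and each $\lambda_j$ has total variation at most $4$.

\begin{lemma}\label{transfer}
Let $\Phi_i$ be a sequence of regular functions, and let $\lambda$, $a_j$, $s$, $\G_j$ refer to $\Phi_i$. If $\E\iint r\,d\lambda\,d\lambda\to0$ as $i\to\infty$, then
\be\label{concl}
\E\Big[\sum_ja_j\Var_{\G_j}(\varphi)+s\sum_ja_j\big(\varphi_j-\Phi_i(0)\big)^2\Big]\to0\,.
\ee
\end{lemma}
{\bf Proof.} Translation invariance and dominated convergence give
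\[
\E\iint r\,d\lambda\,d\lambda=\frac1{|\X_0|}\sum_{X\in\X_0}\E\left[\chi_X\,(\partial_X\Phi_i(0))^2\right],\qquad
\E\int\varphi\,d\lambda=\E\left[\eta_Y\s_Y\,\partial_Y\Phi_i(0)\right].
\]
By (\ref{lam}), $\E\int\varphi\,d\lambda$ is the left side of (\ref{concl}). It is enough to prove that every subsequence has a further subsequence along which $\eta_Y\partial_Y\Phi_i(0)\to0$ almost surely.

Pass to a subsequence along which $\chi_X\partial_X\Phi_i(0)\to0$ almost surely for all $X$. By (\ref{swap}), and since $\G^y$ and $\G$ have the same null sets, this convergence also holds almost surely at the triple $(\o^\xi,\G^y,\s)$, for every $D$. The couplings have full support and the second derivatives are uniformly bounded. We conclude that almost surely
\be\label{van}
\partial_X\Phi_i(y)\to0
\ee
for every finite modification $\eta'$ of $\eta$, every $X$ accessible for $\eta'$, and every finitely supported $y$ with $K+y$ compatible with $\eta'$.

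Integrating (\ref{van}) in $y_X$, we see that a move (M1) changes $\Phi_i$ by a quantity tending to zero. A move (M2) does not change $\Phi_i$ at all. Indeed, by the Gibbs property, summing over the dangling spin produces a constant, so the law of the other spins is unaffected. The sets $A_j$ and the function $\varphi$ depend only on those other spins.

Suppose $\eta_Y=1$, and take a ball $B\supset Y$ from Lemma \ref{dig}. Let $\delta_Y$ be the unit vector of the term $Y$, and let $t>0$. Starting from $K$ or from $K+t\delta_Y$, the moves lead to the same coupling vector. Therefore $\Phi_i(t\delta_Y)-\Phi_i(0)\to0$. The bound on second derivatives gives $\limsup_i|\partial_Y\Phi_i(0)|\le Ct$, and $t$ is arbitrary. \qed

\subsection{Synchronization, ultrametricity of $q$}\label{s4}
Synchronization of overlaps is usually derived from identities for their products \cite{P3}. We have no such identities for $q$ and $r$. Instead we apply Lemma \ref{transfer} to averages over many branches of the tree of $r$.

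\begin{lemma}\label{sync}
Almost surely, $r_{12}=r_{13}$ implies $q^Y_{12}=q^Y_{13}$.
\end{lemma}
{\bf Proof.} Put $\Delta=(q^Y_{12}-q^Y_{13})^2$. We distinguish three cases according to the common value of $r_{12}$ and $r_{13}$.

{\it Nonatomic values.} Let $I$ be the set of points that are not atoms of $\zeta$, and assume $\zeta(I)>0$. Intersect $I$ with the intervals of a finite partition of $[-1,1]$, and let $I_j$ be the pieces with $\zeta_j=\zeta(I_j)>0$. Put $A_j=\{\s':r(\s,\s')\in I_j\}$. By (\ref{gg}) some replica almost surely falls in $A_j$, so $\G(A_j)>0$. The function
\[
\Phi=\sum_ja_j\,\G(\varphi\mid A_j)\,,\qquad a_j=\zeta_j/\zeta(I)\,,
\]
is regular with $s=0$, and each $\lambda_j$ has mass zero. If $I_j$ lies below $I_{j'}$, ultrametricity gives $r(\s',\s'')=r(\s,\s')$ for almost all $(\s',\s'')\in A_j\times A_{j'}$. Hence $\iint r\,d\lambda_j\,d\lambda_{j'}=0$, and
\[
\iint r\,d\lambda\,d\lambda\le16\sum_ja_j^2\,.
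\]
This tends to zero as the partition is refined. Lemma \ref{transfer} yields $\sum_j\zeta_j\,\E v_j\to0$, where $v_j=\Var_{\G_j}(\varphi)$.

Let $w=\G(A_j)$. Apply (\ref{gg}) with $n=m+1$, $m\ge2$, to the function $\frac12\Delta$ times the indicator that $\s^2,\dots,\s^{m+1}\in A_j$. This gives
\[
\E[w^{m+1}v_j]=\frac{m+\zeta_j}{m+1}\,\E[w^mv_j]\,.
\]
The same recursion holds with $v_j$ replaced by $1$. Since moments determine measures on $[0,1]$ and $w>0$, it follows that $\E[v_j\mid w]$ is constant. So $\E[w^2v_j]=\E w^2\,\E v_j\le\zeta_j\,\E v_j$, and
\[
\E\left[\Delta;\;r_{12}=r_{13}\in I\right]\le2\sum_j\E\left[\G(A_j)^2v_j\right]\le2\sum_j\zeta_j\,\E v_j\to0\,.
\]

{\it An atom $c$ with $\zeta([-1,c])=1$.} Take the single set $A_1=\{\s':r(\s,\s')=c\}$ and $\Phi=\G(\varphi\mid A_1)$. By ultrametricity $r=c$ almost everywhere on $A_1\times A_1$, so $\iint r\,d\lambda\,d\lambda=0$. Lemma \ref{transfer}, applied to a constant sequence, shows that $\varphi$ is almost everywhere constant on $A_1$.

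{\it An atom $c$ with $\alpha=\zeta([-1,c])<1$.} Let $A_j$ be the classes of Lemma \ref{casc}(b), with weights $w_j$. For $\alpha<s<1$ put
\[
\Phi_s=\sum_ja_j\,\G(\varphi\mid A_j)\,,\qquad a_j=w_j^s\Big/\sum_{j'}w_{j'}^s\,.
\]
This function is regular with exponent $s$, and $\max_ja_j\to0$ almost surely as $s\downarrow\alpha$. The kernel $r-c$ vanishes between different classes, and $\lambda$ has mass zero. Hence
\[
\iint r\,d\lambda\,d\lambda=\sum_ja_j^2\iint(r-c)\,d\lambda_j\,d\lambda_j\le32\sum_ja_j^2\to0\,.
\]
Since $s>\alpha>0$, Lemma \ref{transfer} shows that the expected variance of $\varphi$ under $\sum_ja_j\G_j$ tends to zero. In particular
\be\label{light}
\E\sum_{j\ne j'}a_ja_{j'}\iint\big(\varphi(\s')-\varphi(\s'')\big)^2\,d\G_j(\s')\,d\G_{j'}(\s'')\to0\,.
\ee
Let $F$ be the event $r_{12}=r_{13}=r_{23}=c$. The left side of (\ref{light}) equals $\E[\Delta\Theta]$, where $\Theta=0$ off $F$, and $\Theta=a_ja_{j'}/(w_jw_{j'})$ if $\s^2\in A_j$ and $\s^3\in A_{j'}$ with $j\ne j'$. The weights are limiting frequencies, so $\Theta$ is a function of $r^{(\infty)}$. By Lemma \ref{casc}(a),
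\[
\E[\Delta\Theta]=\E[\Delta\mid F]\;\E\Theta\,,\qquad\E\Theta=1-\E\sum_ja_j^2\to1\,.
\]
So $\Delta=0$ on $F$. If instead $r_{12}=r_{13}=c<r_{23}$, there is almost surely a replica $l$ in another class $A_j$. Then $q^Y_{12}=q^Y_{1l}=q^Y_{13}$. \qed

\begin{lemma}\label{mono}
Let $\kappa$ be one of the overlaps $q^Y$, or $\kappa=q-r$. Almost surely, $r_{12}<r_{13}$ implies $\kappa_{12}\le\kappa_{13}$.
\end{lemma}
{\bf Proof.} In each case $(\kappa_{ll'})$ is positive semidefinite with entries in $[-1,1]$. By Lemma \ref{sync} it takes equal values on two pairs that share a replica and have the same $r$. Suppose the claim fails. Then there are $c_0$, $\gamma$ and $\varepsilon>0$ such that with positive probability
\be\label{bad}
r_{12}<c_0<r_{13}\,,\qquad\gamma\le\kappa_{12}\le\gamma+\varepsilon\,,\qquad\kappa_{13}\le\gamma-2\varepsilon\,.
\ee
By Lemma \ref{casc}(a), the conditional probability of (\ref{bad}) given $r^{(\infty)}$ is a function of $(r_{12},r_{13})$. By (\ref{gg}), the law of this pair off the diagonal is $\frac12\zeta\otimes\zeta$. Take the indices $l_i$ of Lemma \ref{casc}(c). For all $i\ne j$, the replicas $1,l_i,l_j$ then satisfy (\ref{bad}) with the same probability $\delta>0$.

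Let $P$ be the set of $i\le n$ with $c_i<c_0$ and $\gamma\le\kappa_{1l_i}\le\gamma+\varepsilon$. Let $P'$ be the set of $j\le n$ with $c_j>c_0$ and $\kappa_{1l_j}\le\gamma-2\varepsilon$. We have $\E|P||P'|=n(n-1)\delta$, hence $\E\min(|P|,|P'|)\ge(n-1)\delta$. So for any $m$ and large $n$, both sets have at least $m$ elements with positive probability. On this event keep $m$ elements of each.

If $i\ne j$ and $c_i\le c_j$, then $r_{l_il_j}=r_{l_i1}$, and therefore $\kappa_{l_il_j}=\kappa_{1l_i}$. The off-diagonal entries of $\kappa$ are thus at most $\gamma+\varepsilon$ within $P$, at most $\gamma-2\varepsilon$ within $P'$, and at least $\gamma$ between $P$ and $P'$. Evaluate the quadratic form on the vector equal to $1/m$ on $P$ and $-1/m$ on $P'$. We obtain
\[
0\le(\gamma+\varepsilon)+(\gamma-2\varepsilon)-2\gamma+O(1/m)=-\varepsilon+O(1/m)\,,
\]
which is impossible for large $m$. \qed

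\medskip\noindent
{\bf Proof of Theorem \ref{main}.} Part (iii) is Lemma \ref{ggl}. By Lemmas \ref{sync} and \ref{mono}, $r_{12}\le r_{13}$ implies $q^Y_{12}\le q^Y_{13}$ for every $Y$, and hence $q_{12}\le q_{13}$. If $r_{12}<r_{13}$, Lemma \ref{mono} with $\kappa=q-r$ gives $q_{13}-q_{12}\ge r_{13}-r_{12}>0$. This proves (ii). Finally, $r$ is ultrametric, so $r_{12}\ge r_{13}$ or $r_{12}\ge r_{23}$. By (ii), applied at replica $1$ or at replica $2$, the same inequality holds for $q$ and for each $q^Y$. This proves (i). \qed

\begin{thebibliography}{CGGPV}
\bibitem[AIM]{AIM} AIM Minimum Rank -- Special Graphs Work Group, Zero forcing sets and the minimum rank of graphs, {\it Linear Algebra Appl.} 428 (2008).
\bibitem[AC]{AC} M. Aizenman, P. Contucci, On the stability of the quenched state in mean-field spin-glass models, {\it J. Stat. Phys.} 92 (1998).
\bibitem[AW]{AW} M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, {\it Commun. Math. Phys.} 130 (1990).
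\bibitem[AD]{AD} L.-P. Arguin, M. Damron, Short-range spin glasses and random overlap structures, {\it J. Stat. Phys.} 143 (2011).
\bibitem[AL]{AL} P. M. Aronow, P. Lopatto, Overlap structure of mixed even $p$-spin models, arXiv:2609.17442.
\bibitem[BM]{BM} D. Blackwell, J. B. MacQueen, Ferguson distributions via P\'olya urn schemes, {\it Ann. Statist.} 1 (1973).
\bibitem[BK]{BK} R. M. Burton, M. Keane, Density and uniqueness in percolation, {\it Commun. Math. Phys.} 121 (1989).
\bibitem[CR]{CR} M. Campanino, L. Russo, An upper bound on the critical percolation probability for the three-dimensional cubic lattice, {\it Ann. Probab.} 13 (1985).
\bibitem[Ch]{Ch} V. Choi, Minor-embedding in adiabatic quantum computation II, {\it Quantum Inf. Process.} 10 (2011).
\bibitem[CG]{CG} P. Contucci, C. Giardin\`a, The Ghirlanda-Guerra identities, {\it J. Stat. Phys.} 126 (2007).
\bibitem[CGGPV]{CGGPV} P. Contucci, C. Giardin\`a, C. Giberti, G. Parisi, C. Vernia, Ultrametricity in the Edwards-Anderson model, {\it Phys. Rev. Lett.} 99, 057206 (2007).
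\bibitem[CMS]{CMS} P. Contucci, E. Mingione, S. Starr, Factorization properties in $d$-dimensional spin glasses. Rigorous results and some perspectives, {\it J. Stat. Phys.} 151 (2013).
\bibitem[DC]{DC} G. De las Cuevas, T. S. Cubitt, Simple universal models capture all classical spin physics, {\it Science} 351 (2016).
\bibitem[EA]{EA} S. F. Edwards, P. W. Anderson, Theory of spin glasses, {\it J. Phys. F} 5 (1975).
\bibitem[GG]{GG} S. Ghirlanda, F. Guerra, General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity, {\it J. Phys. A} 31 (1998).
\bibitem[GM]{GM} G. R. Grimmett, J. M. Marstrand, The supercritical phase of percolation is well behaved, {\it Proc. Roy. Soc. London A} 430 (1990).
\bibitem[G]{G} F. Guerra, About the overlap distribution in mean field spin glass models, {\it Int. J. Mod. Phys. B} 10 (1996).
\bibitem[IS]{IS} C. Itoi, Y. Sakamoto, Self-averaging of replica overlaps in the random field Edwards-Anderson model, arXiv:2606.18752.
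\bibitem[JK]{JK} T. J\"org, F. Krzakala, Comment on ``Ultrametricity in the Edwards-Anderson model'', arXiv:0709.0894.
\bibitem[MPV]{MPV} M. M\'ezard, G. Parisi, M. A. Virasoro, {\it Spin Glass Theory and Beyond}, World Scientific (1987).
\bibitem[NRS]{NRS} C. M. Newman, N. Read, D. L. Stein, Proof of single-replica equivalence in short-range spin glasses, {\it Phys. Rev. Lett.} 130, 077102 (2023).
\bibitem[NS]{NS} C. M. Newman, D. L. Stein, Metastate approach to thermodynamic chaos, {\it Phys. Rev. E} 55 (1997).
\bibitem[P1]{P1} D. Panchenko, The Parisi ultrametricity conjecture, {\it Ann. of Math.} 177 (2013).
\bibitem[P2]{P2} D. Panchenko, {\it The Sherrington-Kirkpatrick Model}, Springer (2013).
\bibitem[P3]{P3} D. Panchenko, The free energy in a multi-species Sherrington-Kirkpatrick model, {\it Ann. Probab.} 43 (2015).
\bibitem[Pi]{Pi} J. Pitman, {\it Combinatorial Stochastic Processes}, Lecture Notes in Math. 1875, Springer (2006).
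\bibitem[S]{S} R. H. Schonmann, On the behavior of some cellular automata related to bootstrap percolation, {\it Ann. Probab.} 20 (1992).
\end{thebibliography}
\end{document}
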